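\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{asm}[lemma]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\nf}{nf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\title[Equidistribution of spherical averages]{Equidistribution of spherical averages\\ for actions on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

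\begin{document}

\begin{abstract}
We prove that word spheres equidistribute along every infinite orbit of a Zariski dense hyperbolic group on a finite-volume quotient of a simple Lie group. Gekhtman, Taylor and Tiozzo obtained this after a further Ces\`aro average over the radius. The result holds for every acylindrically hyperbolic group and every finite generating set, and also for linear actions on tori. Convergence is exponentially fast for initial distributions of positive dimension and for Diophantine points of the torus.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the main results}
Let $\Gamma$ be a group with a finite symmetric generating set $S$ and word length $|g|$. Write $S_n=\{g:|g|=n\}$, and let $\sigma_n$ be the uniform probability measure on $S_n$. If $\Gamma$ acts on a space $X$, the spherical average at $x\in X$ is the measure
\[
\sigma_n*\delta_x=\frac1{\#S_n}\sum_{g\in S_n}\delta_{gx}.
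\]
Ergodic theorems describe these averages for almost every $x$. We determine their limit at \emph{every} point with infinite orbit, in the following setting.

\begin{asm}\label{asm}
The group $\Gamma$ is finitely generated and acylindrically hyperbolic, and one of the following holds.
\begin{enumerate}
\item[(i)] $X=G/\Lambda$, where $G$ is a connected noncompact real Lie group with finite center and simple Lie algebra, and $\Lambda$ is a lattice. The group $\Gamma$ acts through a homomorphism $\rho\colon\Gamma\to G$ with $\Ad\rho(\Gamma)$ Zariski dense in $\Ad G$.
\item[(ii)] $X=\TT^d$, $d\ge2$. The group $\Gamma$ acts through a homomorphism to $GL_d(\ZZ)$ whose image is strongly irreducible on $\RR^d$ and has semisimple Zariski closure.
\end{enumerate}
\end{asm}

The homomorphism need not be injective, and in (i) its image need not be discrete. Denote the Haar probability measure of $X$ by $\vol$.

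\begin{introthm}\label{thm:A}
Let Assumption~\ref{asm} hold, and let $S$ be any finite symmetric generating set of $\Gamma$. If $x\in X$ has infinite $\Gamma$-orbit, then for every bounded continuous $f$,
\[
\frac1{\#S_n}\sum_{g\in S_n}f(gx)\longrightarrow\int_X f\,d\vol\qquad(n\to\infty).
\]
\end{introthm}

The same conclusion follows for balls. There is no restriction on the parity or residue class of $n$. On a finite orbit the averages may oscillate, as they do when the Schreier graph is bipartite. On the torus, the points with finite orbit are exactly the rational points.

Gekhtman, Taylor and Tiozzo \cite{GTT} proved that $\frac1N\sum_{n\le N}\sigma_n*\delta_x\to\vol$ for Zariski dense hyperbolic groups. Theorem~\ref{thm:A} removes the average over $n$. It also applies to non-elementary relatively hyperbolic groups, mapping class groups and $\mathrm{Out}(F_d)$, all of which are acylindrically hyperbolic \cite{Osin}. For example, let $\Sigma$ be a closed orientable surface of genus at least two. In any word metric on its mapping class group, the spheres equidistribute from every non-torsion point of $H^1(\Sigma,\RR/\ZZ)$.

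To state a rate, give $X$ the flat metric or the quotient of a right-invariant Riemannian metric. Let $\iota(x)$ be the minimum of $1$ and the injectivity radius at $x$. Let $\|f\|_{\Lip}$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$, and put
\[
W(\nu,\nu')=\sup\{|\nu(f)-\nu'(f)|:\|f\|_{\Lip}\le1\}.
\]
For $K\ge1$ and $0<\kappa\le1$, call a probability measure $\nu$ on $X$ \emph{$(K,\kappa)$-regular at scale $r$} if
\[
\nu\{\iota<r\}\le Kr^\kappa\quad\text{and}\quad\nu(B_r(z))\le Kr^\kappa\ \text{ for all }z\in X.
\]
A point $x\in\TT^d$ is \emph{Diophantine} if for some $M$ we have $\dist(x,p/q)\ge M^{-1}q^{-M}$ for all $p\in\ZZ^d$ and $q\ge1$.

\begin{introthm}\label{thm:B}
In the setting of Theorem~\ref{thm:A}, let $\nu$ be either a probability measure that is $(K,\kappa)$-regular at all scales, or the Dirac mass at a Diophantine point of $\TT^d$. Then there are $C,c>0$ such that
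\[
W(\sigma_n*\nu,\vol)\le Ce^{-cn}\quad\text{for all }n.
\]
\end{introthm}

The proofs use the theorems of B\'enard--He \cite{BH} and He--de Saxc\'e \cite{HS} on random walks. We construct a coding in which an element of $S_n$ is, apart from short initial and final pieces, a random product conditioned to have length exactly $n$. This bounds $\sigma_n$ from above by a sum of about $n$ convolution powers. Such a bound transfers exponentially small estimates for nonnegative functions. It does not transfer cancellation, and it does not transfer convergence without a rate.

To handle cancellation, we split off an initial segment of the word. By a spectral estimate, averaging a function of mean zero over this segment gives a function of very small $L^1$ norm. We then apply the upper bound to its absolute value. To handle an arbitrary starting point, we first show that the atoms of $\sigma_n*\delta_x$ vanish in the limit, by joining words of the coding to inverses of such words. We then pass from small atoms to regularity through blocks of geometrically decreasing lengths.

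\subsection{Organization of the paper}
Section~\ref{s:def} fixes notation. Section~\ref{s:paths} contains geometric and counting estimates for the Cayley graph. The coding is built in Section~\ref{s:coding}. In Section~\ref{s:loops} we show that its loops generate large subgroups, and deduce that atoms vanish. The geometry of $X$ first appears in Section~\ref{s:X}. Both theorems are proved in Section~\ref{s:proof}.

\subsection{Historical remarks}
Equidistribution of words of a given length, from every starting point, goes back to the work of Arnold and Krylov \cite{AK} on rotations. For non-isometric algebraic actions the theory was developed for random walks. Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} treated tori, and their theorem was extended in \cite{HS}. Benoist and Quint \cite{BQ3} proved convergence in Ces\`aro mean on general homogeneous spaces. B\'enard and He \cite{BH} removed that mean for Zariski dense walks on simple groups. They list the case of a walk on a semisimple subgroup of a larger group as open, and we do not treat that case.

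The closest work to ours is \cite{GTT}, from which we take the idea of comparing spheres with random walks on the loops of a coding. The finiteness of our set of states is an instance of Cannon's cone type argument \cite{Cannon}. We cut words at places which all competing shortest paths must approach, as with the bottlenecks used by Bufetov, Klimenko and Series \cite{BKS} for Fuchsian groups. The argument that two maximal components of a coding cannot be joined is that of Calegari and Fujiwara \cite{CF}.

The counting estimates of Section~\ref{s:paths} are tools, and we claim no priority for them. Estimates of this kind are due to Yang \cite{Yang} when there is a strongly contracting element. See Ding and Yang \cite{DY} for growth gaps and genericity in acylindrically hyperbolic groups. We prove the forms that we use.

\section{Definitions and notation}\label{s:def}

The letters $C,c$ denote positive constants which may change from line to line. They may depend on $\Gamma$, $S$, the action, and parameters already fixed.

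Order $S$, and order words first by length and then lexicographically. The least word representing $g$ is its \emph{normal word} $\nf(g)$. Subwords of normal words are normal. We identify elements with their normal words. Put
\[
h=\lim_n\tfrac1n\log\#S_n,\qquad Z_n=e^{-hn}\#S_n .
\]
Then $Z_{n+m}\le Z_nZ_m$, and $Z_n\ge1$ by Fekete's lemma. Cut a word with law $\sigma_n$ into consecutive subwords of prescribed lengths $n_1,\dots,n_k$. Each outcome has probability at most $e^{-hn}$, so
\begin{equation}\label{e:cut}
\text{the joint law of the subwords}\ \le\ Z_{n_1}\cdots Z_{n_k}\;\sigma_{n_1}\otimes\dots\otimes\sigma_{n_k}.
\end{equation}
A set $E\subset\Gamma$ is \emph{small} if $\#(E\cap S_n)\le Ce^{(h-c)n}$ for some $C,c>0$ and all $n$.

By a theorem of Balasubramanya \cite{Bal}, $\Gamma$ has a non-elementary acylindrical action on a quasi-tree $Y$. By a theorem of Kerr \cite{Kerr}, $Y$ maps to an $\RR$-tree $\T$ with bounded additive distortion of distances. Fix $o\in Y$ and put $\|g\|=d_Y(o,go)$. We regard elements of $\Gamma$ as points of $\T$ through the orbit map. We write $d(g,g')$ for their distance and $[g,g']$ for the segment between them in $\T$. After rescaling,
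\[
\|g\|\le|g|,\qquad d(g,g')\le|g^{-1}g'|,\qquad\bigl|d(g,g')-\|g^{-1}g'\|\bigr|\le1 .
\]
Acylindricity is used in the following form.
\begin{enumerate}
\item[(Ac)] For every $r$ there are $R_r,N_r$ such that, if $\|w\|\ge R_r$ and $y,y'\in\T$, then at most $N_r$ elements $z\in\Gamma$ satisfy $d(z,y)\le r$ and $d(zw,y')\le r$.
\end{enumerate}
Indeed, for two such elements $z_0,z$, the element $z_0^{-1}z$ moves both $o$ and $wo$ by at most $2r+1$.

A path in the Cayley graph from $g$ to $g'$ \emph{covers} a segment $I\subset\T$ if $I\subset[g,g']$. Joining its consecutive vertices by segments gives a curve in $\T$ which visits every point of $I$. Taking first visits, we assign to each $y\in I$ a vertex $z(y)$ of the path with $d(z(y),y)\le1$. This assignment is monotone. The length of $I$ is written $|I|$.

\section{Structure of shortest paths}\label{s:paths}

\subsection{Paths covering a common segment}
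Two paths which cross the same segment at a definite speed must often come close in the word metric.

\begin{lemma}\label{l:meet}
There is $R$ such that for every $A\ge1$ there is $D(A)$ with the following property. Suppose that two paths of length at most $A|I|$ cover a segment $I$ with $|I|\ge R$. Then there are at least $|I|/(4R)$ pairs of vertices $(z,z')$, one on each path, with $|z^{-1}z'|\le D(A)$. These vertices lie within distance $1$ of $I$, and no vertex of either path is used twice.
\end{lemma}

\begin{proof}
Put $R=R_4+3$. Mark points $y_0,\dots,y_k$ on $I$ at spacing $R$, with $k\ge|I|/(2R)$. Let $z_i,z_i'$ be the corresponding vertices of the two paths. Each path has length at most $2ARk$, so it spends more than $8AR$ steps on at most $k/4$ of the $k$ pieces. Thus for at least $k/2$ indices $i$, both $w=z_i^{-1}z_{i+1}$ and $w'=(z_i')^{-1}z'_{i+1}$ have word length at most $8AR$.

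For such an index, $\|w'\|\ge R_4$, and $u=z_i^{-1}z_i'$ satisfies $d(u,1)\le4$ and $d(uw',w)\le4$. By (Ac), each of the finitely many pairs $(w,w')$ allows only finitely many $u$.
\end{proof}

\subsection{Joining}

\begin{lemma}\label{l:join}
Every finite-index subgroup of $\Gamma$ contains a finite set $F$ with the following property, for some constant $C$. Given $a_0,\dots,a_k\in\Gamma$, there are $f_1,\dots,f_k\in F$ such that the elements $g_i=a_0f_1a_1\cdots f_ia_i$ satisfy, for $1\le i\le k$:
\begin{enumerate}
\item[(a)] $|d(1,g_i)-d(1,g_{i-1})-\|a_i\||\le C$;
\item[(b)] $g_{i-1}$ and $g_{i-1}f_i$ lie within distance $C$ of $[1,g_k]$;
\item[(c)] $g_{i-1}$ belongs to a set of at most $C$ elements determined by $g_k$ and $\lfloor d(1,g_{i-1})\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ consist of the $q$-th powers of three independent loxodromic elements of the subgroup. The pairwise Gromov products at $o$ of these powers, and of their inverses, are bounded independently of $q$. So each of $g_{i-1}$ and $a_i$ has large cancellation with at most one element of $F$. Hence we can choose $f_i$ inductively so that $J_i=[g_{i-1},g_{i-1}f_i]$ overlaps each of $[1,g_{i-1}]$ and $[g_{i-1}f_i,g_i]$ in length at most $C_0$, with $C_0$ independent of $q$.

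Take $q$ large. Then $[1,g_i]$ contains $[1,g_{i-1}]$ except for a final piece of length $C_0$, and contains $J_i$ except for a piece of length $C_0$ at each end. This gives (a), and by induction it gives (b) with constant $2C_0$.

Put $t=\lfloor d(1,g_{i-1})\rfloor$. The points $g_{i-1}$ and $g_{i-1}f_i$ lie within a distance $r=r(C_0)$ of the points of $[1,g_k]$ at distances $t$ and $t+\|f_i\|$ from $1$. Here we use the endpoint if the segment is shorter. We may assume that $\|f\|\ge R_r$ for all $f\in F$, and then (Ac) gives (c).
\end{proof}

\subsection{Growth and progress}

\begin{lemma}\label{l:growth}
The numbers $Z_n$ are bounded, and for all $t\ge0$,
\begin{equation}\label{e:shell}
\sum_{t\le\|g\|<t+1}e^{-h|g|}\le C .
\end{equation}
\end{lemma}

\begin{proof}
Let $E$ be a finite set of elements with $t\le\|g\|<t+1$. Lemma~\ref{l:join} gives a map $E^{k+1}\to\Gamma$, $(a_i)\mapsto g_k$. By (a), the sequence $(\lfloor d(1,g_i)\rfloor)_i$ takes at most $C^{k+1}$ values. By (c), the map is therefore at most $C^{k+1}$-to-one, with $C$ independent of $t$ and $E$. Also $|g_k|\le\sum|a_i|+Ck$, which is at most $C_Ek$. Hence
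\[
\Bigl(\sum_{a\in E}e^{-h|a|}\Bigr)^{k+1}\le C^{k+1}\sum_{|g|\le C_Ek}e^{-h|g|}=C^{k+1}e^{o(k)} .
\]
Letting $k\to\infty$ proves \eqref{e:shell}.

Since $\|g\|\le|g|$, we get $\sum_{j\le n}Z_j\le C(n+1)$. So $Z_j+Z_{n-j}\le2C$ for some $j$, and $Z_n\le Z_jZ_{n-j}\le C^2$.
\end{proof}

In particular, the factor in \eqref{e:cut} is at most $C^k$.

\begin{lemma}\label{l:slow}
There is $\eps\in(0,1)$ such that the set $\{g:\|g\|<2\eps|g|\}$ is small.
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that for $\eta>0$ and all sufficiently large $T$, every geodesic word $b_1\cdots b_k$ with $|b_i|=T$ satisfies
\begin{equation}\label{e:super}
\|b_1\cdots b_k\|\ge\sum_i\|b_i\|-5k\eta T .
\end{equation}
Put $x_i=b_1\cdots b_i$ and $I_i=[x_{i-1},x_i]$. Any two of these segments overlap in length less than $\eta T$. Otherwise, apply Lemma~\ref{l:meet} to the middle third of an overlap of length $\eta T$. We obtain vertices in two different blocks at word distance at most $D(3/\eta)$. Each is at least $\eta T/3-1$ steps from the ends of its block. For large $T$ this is impossible on a geodesic.

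Now build $[1,x_j]$ successively, as a union of pieces each contained in some $I_i$ with $i\le j$. To pass to $[1,x_{j+1}]$, we erase a final part lying in $I_{j+1}$ and append one piece. Each erasure removes some pieces entirely and at most one partially. At most $k$ pieces are ever created, so at most $2k$ portions are erased, each of length less than $\eta T$. Thus $d(1,x_k)\ge\sum|I_i|-4k\eta T$, which gives \eqref{e:super}.

\smallskip
\noindent\emph{Step 2.} Let $\eps_0>0$ and $\eta=\eps_0/20$. By \eqref{e:shell},
\[
\sum_{N<T\le2N}\sigma_T\{\|g\|<\eps_0T\}\le C(\eps_0N+1).
\]
So there is a $T$ satisfying Step~1 with $\sigma_T\{\|g\|<\eps_0T\}\le C\eps_0$, where $C$ does not depend on $\eps_0$.

Cut $g\in S_n$ into $k=\lfloor n/T\rfloor$ blocks of length $T$ and a remainder. If at least half of the blocks have $\|b_i\|\ge\eps_0T$, then \eqref{e:super} gives $\|g\|\ge\eps_0n/5$ for large $n$. By \eqref{e:cut}, the opposite event has probability at most $C^{k+1}\eps_0^{k/2}$. Take $\eps_0$ small and $\eps=\eps_0/10$.
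\end{proof}

We keep this $\eps$ from now on.

\section{The Markov coding}\label{s:coding}

The coding will have finitely many states. Its edges are labelled by words of unbounded length, which form a small set.

\subsection{Bottlenecks}
Fix a large integer $T_0$, to be specified in the proof of Lemma~\ref{l:gates}. Consider the inequality
\begin{equation}\label{e:good}
\|w\|\ge\eps(|w|-T_0).
\end{equation}
A normal word is \emph{left-good} if all its suffixes satisfy \eqref{e:good}. It is \emph{right-good} if all its prefixes do.

\begin{lemma}\label{l:neck}
There is $D_1$ such that, whenever $u$ is left-good and $v$ is right-good, one of the following holds:
\begin{enumerate}
\item[(a)] some prefix $x$ of $v$ with $|x|\le D_1$ satisfies $|ux|<|u|+|x|$;
\item[(b)] $\|u'v'\|\ge\|u'\|+\|v'\|-D_1$ for every suffix $u'$ of $u$ and prefix $v'$ of $v$, and every geodesic from $1$ to $uv$ passes within word distance $D_1$ of $u$.
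\end{enumerate}
\end{lemma}

\begin{proof}
Translate the junction to the identity. Let $p_i$ be the inverse of the suffix of $u$ of length $i$, and let $q_j$ be the prefix of $v$ of length $j$. Then $d(1,p_i)\ge\eps(i-T_0)-1$, and similarly for $q_j$. Let $M$ be a large constant.

Suppose first that some $[1,p_i]$ and $[1,q_j]$ share a segment $[1,y]$ of length $M$. Stop each of the paths $(p_i)$ and $(q_j)$ as soon as it covers $[1,y]$. It is then within $M+1$ of $1$ in $\T$, so its length is at most $2M/\eps$. Apply Lemma~\ref{l:meet} to the far half of $[1,y]$. We find $i,j\in[M/2-1,2M/\eps]$ with $|p_i^{-1}q_j|\le D(4/\eps)<i+j$. This gives (a).

Otherwise all these overlaps are shorter than $M$, which gives the inequality in (b). Let $\gamma$ be a geodesic from $p_{|u|}$ to $q_{|v|}$, and put $D_0=D(12/\eps)$. Among the pairs $(i,j)$ such that $\gamma$ passes within word distance $D_0$ of both $p_i$ and $q_j$, choose one with $i+j$ minimal. It suffices to bound $\max(i,j)$.

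By symmetry, suppose that $i\ge j$ and $i$ is large. The middle third $I$ of $[1,p_i]$ has length at least $\eps i/4>M+D_0$. The part of $\gamma$ between the vertices near $p_i$ and $q_j$ therefore covers $I$. Its length is at most $2i+2D_0\le12|I|/\eps$. Apply Lemma~\ref{l:meet} to this path and to $p_0,\dots,p_i$. Then $\gamma$ passes within $D_0$ of some $p_{i'}$ with $i'<i$, contrary to minimality.
\end{proof}

\begin{cor}\label{c:finite}
As $u$ ranges over left-good words, there are only finitely many different sets $\{v\text{ right-good}:\text{the word }uv\text{ is normal}\}$.
\end{cor}

\begin{proof}
By Lemma~\ref{l:neck}, the word $uv$ fails to be normal exactly when $\nf(ux)\nf(x^{-1}v)$ precedes it for some $x$ with $|x|\le D_1$. For each such $x$, record the integer $|ux|-|u|$. Record also whether one of $\nf(ux)$ and $u$ is a prefix of the other and, if not, which has the smaller letter at the first difference. In the prefix case the leftover word is $\nf(x)$ or $\nf(x^{-1})$, according to the sign of the recorded integer. These data take finitely many values, and together with $v$ they decide every comparison.
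\end{proof}

\subsection{Gates and states}
Fix an integer $T\ge T_0+2D_1/\eps$.

\begin{definition}
Let $w=upv$ be a normal word with $|u|$ divisible by $T$ and $|p|=T$. The block $p$ is a \emph{gate} of $w$ if $\|p\|\ge2\eps T$, the words $u$ and $up$ are left-good, and the words $v$ and $pv$ are right-good.
\end{definition}

Let $p$ be a gate, $u'$ a suffix of $u$, and $v'$ a prefix of $v$. Since $w$ is geodesic, Lemma~\ref{l:neck}(b) applies at both ends of $p$. It gives
\[
\|u'pv'\|\ge\eps(|u'|+|v'|-2T_0)+2\eps T-2D_1\ge\eps(|u'pv'|-T_0).
\]
So every subword containing a gate satisfies \eqref{e:good}. This has the following consequence.
\begin{enumerate}
\item[(G)] If $p$ is a gate of $upv$, then the gates after $p$ are those of the word $pv$, and the gates before $p$ are those of the word $up$.
\end{enumerate}

\begin{lemma}\label{l:gates}
The normal words with at most two gates form a small set.
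\end{lemma}

\begin{proof}
Let $w\in S_n$ and $k=\lfloor n/T\rfloor$, with $n$ large. Call the positions $0,T,\dots,kT$ \emph{sites}. Call a closed interval $J$ of positions \emph{slow} if $|J|\ge T_0$ and its subword $w_J$ has $\|w_J\|<2\eps|J|$.

If neither end of a block lies in a slow interval, the block is a gate. So if $w$ has at most two gates, at least $(k-2)/2$ sites lie in slow intervals. A minimal cover of these sites by slow intervals splits into two families of disjoint intervals. One of the two families covers at least $k/5$ sites.

By \eqref{e:cut} and Lemma~\ref{l:slow}, all members of a given disjoint family are slow with probability at most $C\prod_JCe^{-c|J|}$. These constants do not depend on $T_0$ or $T$. An interval $J$ contains at most $1+|J|/T_0$ sites. Assign each interval to its first site and sum over families. The total probability is at most
\[
C\,2^{-k/5}\Bigl(1+\sum_{m\ge T_0}(m+1)\,Ce^{-cm}\,2^{1+m/T_0}\Bigr)^{k+1}.
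\]
Choose $T_0$ so that the inner sum is at most $1/10$. Since $1.1\cdot2^{-1/5}<1$, the lemma follows.
\end{proof}

A \emph{head} is a normal word $y=up$ ending with a gate $p$. Its \emph{state} is the pair $(p,V(y))$, where
\[
V(y)=\{v:\ upv\text{ is normal and has }p\text{ as a gate}\}.
\]
By Corollary~\ref{c:finite} there are finitely many states.

Let $b\in V(y)$. By (G), whether $yb$ is a head depends only on $pb$. Suppose it is, and let $p'$ be its last gate. Using (G) at $p$ and at $p'$, we obtain
\[
V(yb)=\{v:\ bv\in V(y)\text{ and }p'\text{ is a gate of }pbv\}.
\]
Thus the state of $yb$ is determined by $b$ and the state of $y$.

Define a directed graph on the states. From $(p,V)$ draw an edge labelled $b$ for each $b\in V$ such that $pb$ is a head with exactly two gates. The edge ends at the state just described. An \emph{initial word} is a head with exactly one gate. A \emph{final word} at $(p,V)$ is a word $v\in V$, possibly empty, such that $p$ is the only gate of $pv$.

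Cutting after each gate gives a bijection between normal words having a gate and triples of the following form: an initial word, a path starting at its state, and a final word at the end of that path. By Lemma~\ref{l:gates}, the initial words, edge labels, final words and words without gates form small sets.

\subsection{Spheres and random walks}

\begin{prop}\label{p:renewal}
There are small sets $E$ and $U_i,A_i,V_i$ $(1\le i\le q)$, the latter nonempty, with the following properties.
\begin{enumerate}
\item[(a)] The map $(i,u,a_1,\dots,a_k,v)\mapsto ua_1\cdots a_kv$, where $k\ge0$, $u\in U_i$, $a_j\in A_i$ and $v\in V_i$, is a bijection onto $\Gamma\setminus E$. Word lengths add in each such product.
\item[(b)] The formula $\theta_i(a)=e^{-h|a|}$ defines a probability measure on $A_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M(s)$ be the finite matrix whose entries are the sums of $e^{-s|b|}$ over the edges between two states. It is finite and continuous for $s>h-c$.

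Every state is reachable from an initial word, and $\sum_ge^{-s|g|}$ converges for $s>h$. Hence $M(s)$ has spectral radius less than $1$ for $s>h$. The series diverges at $s=h$, so $M(h)$ has spectral radius exactly $1$. Choose one vertex in each strongly connected component of spectral radius $1$, and number these vertices $1,\dots,q$.

By the Perron--Frobenius theorem, the first-return loops at $i$ have total weight $1$ at $s=h$. Deleting the chosen vertices leaves a matrix of spectral radius less than $1$ at $s=h$, and hence also for some $s<h$. So the paths with no chosen vertex in their interior have a small set of labels.

In particular, the first-return loops have finite mean length. The sum of $e^{-s|\cdot|}$ over all loops at $i$ is therefore at least $c/(s-h)$ as $s\downarrow h$. A path between two distinct chosen vertices would give $\sum_ge^{-s|g|}\ge c/(s-h)^2$, contrary to Lemma~\ref{l:growth}. So each word visits at most one of the chosen vertices.

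Let $E$ consist of the words which visit none, including those without gates. Cut every other word at its visits to the chosen vertex $i$. Let $U_i$, $A_i$ and $V_i$ be the sets of first, intermediate and last pieces.
\end{proof}

Since $A_i$ is small, $\theta_i$ has a finite exponential moment.

\begin{cor}\label{c:dom}
There is $c_*\in(0,1)$ such that for every $\gamma\in(0,1/4)$,
\begin{equation}\label{e:dom}
\sigma_n\le\omega_n+\sum_{i=1}^q\ \sum_{c_*n\le k\le n}\alpha_{i,n}*\theta_i^{*k}*\beta_{i,n}.
\end{equation}
Here $\alpha_{i,n},\beta_{i,n}$ are measures of bounded mass supported in $\{|g|\le\gamma n\}$. The measure $\omega_n$ has mass at most $Ce^{-cn}$, with $C,c$ depending on $\gamma$.
\end{cor}

\begin{proof}
Use $\sigma_n(g)\le e^{-h|g|}$, and let $\alpha_{i,n},\beta_{i,n}$ be the weights $e^{-h|\cdot|}$ on the elements of $U_i,V_i$ of length at most $\gamma n$. The terms with $g\in E$, or with a longer $u$ or $v$, have exponentially small total mass. In the remaining terms $\sum|a_j|\ge n/2$. By the exponential moment, those with $k<c_*n$ have exponentially small mass if $c_*$ is small.
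\end{proof}

\section{Loops of the coding}\label{s:loops}

Fix $i$ and omit it from the notation. Let $\A$ be the free semigroup generated by $A$, and put $\A_j=\A\cap S_j$. Let $H$ be the group generated by $A$. Let $K_j$ be the group generated by the elements $a^{-1}a'$ with $a,a'\in\A_j$.

For independent $a_1,a_2,\dots,b_1,b_2,\dots$ with law $\theta$, consider the geodesic rays
\[
\xi=a_1a_2\cdots,\qquad\zeta=b_1^{-1}b_2^{-1}\cdots .
\]
Write $\xi(s),\zeta(s)$ for their vertices at word distance $s$ from the identity. The times at which a factor ends are the \emph{renewal times}. Let $p$ be the greatest common divisor of the lengths in $A$. By the renewal theorem, each large $j\in p\ZZ$ is a renewal time with probability
\begin{equation}\label{e:ren}
e^{-hj}\#\A_j\ge c .
\end{equation}
Given that $j$ is a renewal time of the ray in question, $\xi(j)$ is uniform in $\A_j$ and $\zeta(j)$ is uniform in $\A_j^{-1}$.

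\subsection{The subgroups generated by loops}

\begin{prop}\label{p:index}
The group $H$ has finite index in $\Gamma$, and so does $K_\ell$ for some $\ell$.
\end{prop}

\begin{proof}
\emph{Step 1: typical loops.} By the subadditive ergodic theorem, $\|\xi(s)\|/s$ and $\|\zeta(s)\|/s$ converge almost surely to the same constant $\tau$. Lemma~\ref{l:slow} gives $\tau\ge2\eps$. The times farther than $D'$ from every renewal time have an almost sure density $\eta$, which tends to $0$ as $D'\to\infty$. Fix $D'$ with $\eta\le\eps/(20R)$, and let $B$ be the word ball of radius $D(1/\eps)+2D'$.

Take $F$ from Lemma~\ref{l:join}, fix $g_*\in\Gamma$, and let $m\to\infty$ in $p\ZZ$. With probability tending to one, the following hold uniformly for $s\le m$, with deterministic bounds on the errors.
\begin{enumerate}
\item[(T1)] $\|\xi(s)\|=\tau s+o(m)$ and $\|\zeta(s)\|=\tau s+o(m)$.
\item[(T2)] On each ray, $\eta s+o(m)$ of the times in $[0,s]$ are farther than $D'$ from every renewal time.
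\item[(T3)] If $x\in Fg_*F$ and $x^{-1}H\in\Gamma/H$ has infinite $H$-orbit, then only $o(m)$ renewal times $s\le m$ of $\zeta$ satisfy $\zeta(s)^{-1}x^{-1}\in BH$.
\end{enumerate}
For (T3), note that the Markov operator of $\theta$ on $\ell^2$ of an infinite $H$-orbit has no nonzero fixed vector. By the mean ergodic theorem, the walk spends a vanishing expected fraction of its time in any finite set.

Let $j\in p\ZZ\cap[m/3,2m/3]$. Call $a\in\A_j$, or $b\in\A_j^{-1}$, \emph{typical} if it satisfies the conditions above on $\xi$, respectively $\zeta$, up to time $j$. By \eqref{e:ren}, there are at least $ce^{hj}$ typical elements of each kind.

\smallskip
\noindent\emph{Step 2: a coincidence.} There are at least $cme^{hm}$ typical pairs $(a,b)$ with $|a|+|b|=m$. Lemma~\ref{l:join}, applied to $a,g_*,b$, assigns to each pair an element $g=axb$ with $x\in Fg_*F$. These elements lie in a ball of cardinality at most $Ce^{hm}$. So some $(g,x)$ arises from at least $cm$ pairs, and these pairs have distinct first entries. By Lemma~\ref{l:join}(c), two of them satisfy
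\begin{equation}\label{e:coinc}
axb=a'xb'=g,\qquad d(1,a')-d(1,a)\ge cm .
\end{equation}
Here $c$ may depend on $g_*$.

\smallskip
\noindent\emph{Step 3: the index of $H$.} The points $a$, $ax$ and $a'$ lie at bounded distance from $[1,g]$, and $d(a,ax)$ is bounded. Hence the path of $a'$ from $1$ and the path of $b$ from $ax$ cover a common segment $I$ with $|I|\ge cm$. Shorten $I$ by $1$ at each end. By (T1), each of these paths has a subpath covering $I$ of length at most $|I|/\tau+o(m)\le|I|/\eps$.

Lemma~\ref{l:meet} gives $|I|/(4R)$ pairs of vertices at word distance at most $D(1/\eps)$. By (T2), at most $|I|/(10R)+o(m)$ of the pairs involve a time farther than $D'$ from a renewal time. The renewal vertices of $a'$ lie in $H$. So for at least $cm$ renewal times $s$ of $b$, its vertex $b(s)$ satisfies $axb(s)\in HB$. As $a\in H$, this says that $b(s)^{-1}x^{-1}\in BH$.

By (T3), the $H$-orbit of $x^{-1}H$ is finite. It also meets the finite set $BH/H$. The union of all finite $H$-orbits meeting $BH/H$ is a finite set $\{z_1H,\dots,z_rH\}$, independent of $g_*$. We have shown that $g_*^{-1}\in\bigcup_lFz_lHF$ for every $g_*\in\Gamma$.

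Thus finitely many cosets of conjugates of $H$ cover $\Gamma$. By B.~H.~Neumann's lemma, one of the subgroups in such a cover has finite index. So $H$ has finite index.

\smallskip
\noindent\emph{Step 4: length is not a homomorphism.} Suppose that a homomorphism $\chi\colon H\to\ZZ$ satisfies $\chi(a)=|a|$ on $\A$. Repeat Steps~1 and~2 with $F\subset H$ and $g_*=1$. In \eqref{e:coinc} we have
\[
2|a|-m+\chi(x)=\chi(g)=2|a'|-m+\chi(x).
\]
Hence $|a|=|a'|$. By (T1), this contradicts the inequality in \eqref{e:coinc}.

\smallskip
\noindent\emph{Step 5: the groups $K_\ell$.} For $b\in\A$ and $a,a'\in\A_j$ we have
\[
a^{-1}a'=(ba)^{-1}(ba'),\qquad b^{-1}(a^{-1}a')b=(ab)^{-1}(a'b).
\]
So $K_\infty=\bigcup_jK_j$ is a directed union, and $K_\infty\subset bK_\infty b^{-1}$. The group $bK_\infty b^{-1}$ depends only on $|b|$, and it can only grow when $b$ is replaced by $bb'$ with $b'\in\A$. Therefore $K=\bigcup_{b\in\A}bK_\infty b^{-1}$ is a directed union and is normal in $H$.

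The image of $a\in\A$ in $H/K$ depends only on $|a|$. This defines a surjective homomorphism $p\ZZ\to H/K$, which by Step~4 is not an isomorphism. Thus $K$ has finite index in $\Gamma$ and is finitely generated. It follows that $K=bK_\infty b^{-1}$ for some $b$. By normality $K=K_\infty$, and by finite generation $K=K_\ell$ for some $\ell$.
\end{proof}

\subsection{Atoms of spherical averages}

\begin{cor}\label{c:atoms}
If $\Gamma$ acts on a set and $\Gamma x$ is infinite, then $\max_y\sigma_n*\delta_x\{y\}\to0$.
\end{cor}

\begin{proof}
Let $\mu$ be the uniform measure on $\A_\ell$. For a probability measure $\nu$ on $\Gamma x$,
\[
\|\mu*\nu\|_2^2=\|\nu\|_2^2-\tfrac12\sum_{a,a'}\mu(a)\mu(a')\|\nu-a^{-1}a'\nu\|_2^2 .
\]
Suppose that $\|\nu\|_2^2\ge\alpha>0$. Then some point has mass at least $\alpha$, and its $K_\ell$-orbit is infinite. At most $2/\alpha$ points have mass at least $\alpha/2$. So within $2/\alpha$ steps by generators $a^{-1}a'$ we reach a point of mass less than $\alpha/2$. One of these steps changes the mass by at least $\alpha^2/4$. Hence convolution by $\mu$ lowers $\|\nu\|_2^2$ by at least some $c(\alpha)>0$.

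Consequently there is $M(\alpha)$ such that every measure
\[
\delta_{g_0}*\mu*\delta_{g_1}*\dots*\mu*\delta_{g_M}*\delta_x,\qquad M\ge M(\alpha),
\]
has all atoms smaller than $\sqrt\alpha$.

Now let $g$ have law $\sigma_n$. With probability tending to one, it has a decomposition as in Proposition~\ref{p:renewal} with $|u|+|v|\le n/2$. Condition on $i,u,v$. The middle part is then uniform in $\A_j$ for some $j\ge n/2$.

Call an interval $[t\ell,(t+1)\ell]$, $t\in\ZZ$, \emph{free} if both its ends are renewal times. The renewal times of $\xi$ form a random walk modulo $\ell$, so infinitely many of them are divisible by $\ell$. Each of these starts a free interval with a fixed positive conditional probability. Thus $\xi$ almost surely has infinitely many free intervals. By \eqref{e:ren}, the middle part of $g$ has at least $M(\alpha)$ of them with probability tending to one. Given the set of free intervals and the letters outside them, their contents are independent with law $\mu$. The corollary follows.
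\end{proof}

\section{Spherical averages on the homogeneous space}\label{s:X}

Let $\mathfrak g$ be the Lie algebra of $G$ in case (i), and $\RR^d$ in case (ii). Write $gw$ for the linear action of $\Gamma$ on $\mathfrak g$. On the torus, $\exp(w)x$ means $x+w$. In both cases $g\exp(w)x=\exp(gw)gx$.

Choose $L\ge2$ so that each $g$ is $L^{|g|}$-Lipschitz on $X$ and on $\mathfrak g$, and so that $\iota(gx)\ge L^{-|g|}\iota(x)$. In this section $\|w\|$ denotes a norm on $\mathfrak g$.

\subsection{Results on random walks}
Let $\theta$ be one of the measures $\theta_i$. It has an exponential moment. By Proposition~\ref{p:index} its support generates a finite-index subgroup, whose image again satisfies (i) or (ii) of Assumption~\ref{asm}. The following known results therefore apply.

\begin{enumerate}
\item[(F1)] \emph{Expansion} (positivity of the top Lyapunov exponent and large deviations; see \cite{BQbook}). There are $C,c$ such that $\theta^{*k}\{g:\|gw\|<e^{ck}\|w\|\}\le Ce^{-ck}$ for all $w\ne0$ and all $k$.

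\item[(F2)] \emph{Recurrence} (\cite{EM,BQrec}; see also \cite{BH24}). There are $C,c$ such that $\theta^{*k}*\delta_x\{\iota<r\}\le Cr^c$ for all $x$ and $r>0$, provided $k\ge C(1+|\log\iota(x)|)$. This is trivial for compact $X$.

\item[(F3)] \emph{Case} (i) \cite[Theorem 1.2]{BH}. For each $\kappa\in(0,1]$ there is $\epsilon>0$ such that the following holds for all small $\delta$. Suppose a probability measure $\nu$ satisfies $\nu(B_r(z))\le r^\kappa$ for all $z$ and all $r\in[\delta,\delta^\epsilon]$. Then for $k\ge|\log\delta|$,
\[
W(\theta^{*k}*\nu,\vol)\le\delta^\epsilon+2\nu\{\iota\le\delta^\epsilon\}.
\]

\item[(F4)] \emph{Case} (ii) \cite[Corollary 1.5]{HS}. There are $C,c$ with the following property. Let $a\in\ZZ^d\setminus\{0\}$, $0<t<1/2$ and $k\ge C\log(\|a\|/t)$. If $|\widehat{\theta^{*k}*\delta_y}(a)|\ge t$, then $y$ lies within $e^{-ck}$ of a rational point with denominator at most $(\|a\|/t)^C$.
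\end{enumerate}

In case (i) we also use a standard consequence of the spectral gap of $G/\Lambda$. Some even tensor power of the representation of $G$ on $L^2_0(X)$, the functions of mean zero, embeds in a multiple of $L^2(G)$; see \cite{KM,Nevo}.

\subsection{Separation of points}
Put $\Delta(x,y)=\min\{\iota(x),\dist(x,y)\}$.

\begin{lemma}\label{l:stage}
There are $b,C,c>0$ such that $\Delta(x,y)\ge e^{-bn}$ implies
\[
\sigma_n\{g:\Delta(gx,gy)<e^{-bn/6}\}\le Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{e:dom} with small $\gamma$. The outer factors change norms and $\iota$ by at most $L^{\gamma n}$ each, and the sum has $O(n)$ terms. So (F1) and (F2) give a constant $c_1\in(0,1)$ such that, for every $\eta>0$,
\begin{align}
\sigma_n\{g:\|gw\|<e^{c_1n}\|w\|\}&\le Ce^{-cn}&&(w\ne0),\label{e:exp}\\
\sigma_n\{g:\iota(gx)<e^{-\eta n}\}&\le C_\eta e^{-c_\eta n}&&(\iota(x)\ge e^{-c_1n}).\label{e:rec}
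\end{align}

Put $M=2+\log L$, $\beta=c_1/(4M)$ and $b=c_1\beta$. Fix an integer $J\ge12M/b$. We may assume that $n$ is large. Write $n=n_0+Jm$ with $m=\lfloor(1-\beta)n/J\rfloor$. By \eqref{e:cut} we may replace $\sigma_n$ by $\sigma_m^{*J}*\sigma_{n_0}$, at the cost of a constant factor. Let $(x_j,y_j)$ be the image of $(x,y)$ after $n_0+jm$ letters have acted, and put $s_j=-\log\dist(x_j,y_j)$. Then
\[
s_0\le bn+n_0\log L\le c_1n/4+O(1).
\]
By repeated use of \eqref{e:rec}, outside an event of exponentially small probability we have $\iota(x_j)\ge e^{-c_1m}$ for $0\le j\le J$.

If $s_j<Mm$, then $s_{j+1}\le2Mm$. If $s_j\ge Mm$, write $y_j=\exp(w)x_j$ with $\|w\|$ comparable to $e^{-s_j}$. For the next block $g$ we have $\|gw\|\le Ce^{-2m}$, which is much smaller than $\iota(x_{j+1})$. So $e^{-s_{j+1}}$ is comparable to $\|gw\|$. By \eqref{e:exp}, outside a further event of exponentially small probability,
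\[
s_{j+1}\le\max\{2Mm,\ s_j-c_1m/2\}\qquad(0\le j<J).
\]
Since $Jc_1m/2>s_0$, we get $s_J\le2Mm\le bn/6$. Also $\iota(x_J)\ge e^{-m}\ge e^{-bn/6}$.
\end{proof}

\begin{prop}\label{p:regular}
There are $K,\kappa$ with the following property. If $\Gamma x$ is infinite and $N\ge1$, then for all sufficiently large $n$ the measure $\sigma_n*\delta_x$ is $(K,\kappa)$-regular at all scales $r\ge e^{-N}$.
\end{prop}

\begin{proof}
\emph{Step 1.} We show that for all $y\ne y'$ and $r>0$,
\begin{equation}\label{e:pair}
\limsup_{n\to\infty}\sigma_n\{g:\Delta(gy,gy')<r\}\le Cr^c,
\end{equation}
with constants independent of $y,y'$. Let $r$ be small and put $\ell=\lfloor(6/b)\log(1/r)\rfloor$. For large $n$, cut a word of length $n$ from left to right into blocks of lengths $\ell,2\ell,\dots,2^{s-1}\ell$ and a last block of length in $[2^s\ell,3\cdot2^s\ell)$.

The blocks act from right to left, and each is at least one sixth as long as the one acting before it. The first to act has length at least $n/2$, so the hypothesis of Lemma~\ref{l:stage} holds for it when $n$ is large. Say that a block of length $m$ \emph{succeeds} if $\Delta\ge e^{-bm/6}$ after it acts. Success of one block gives the hypothesis of the lemma for the next. If all succeed, the final value of $\Delta$ is at least $e^{-b\ell/6}\ge r$.

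Consider the event that the first failure occurs at the block of length $m$. Apply \eqref{e:cut} to just three subwords: this block and the parts on either side of it. The event has probability at most $Ce^{-cm}$. Summing over the blocks gives $Ce^{-c\ell}$, which proves \eqref{e:pair}.

\smallskip
\noindent\emph{Step 2.} Write $\nu_n=\sigma_n*\delta_x$. By \eqref{e:pair}, $\limsup_n\nu_n\{\iota<r\}\le Cr^c$. Fix $n_0$. From $\nu_n\le C\sigma_{n-n_0}*\nu_{n_0}$ and the Cauchy--Schwarz inequality,
\[
\sup_z\nu_n(B_r(z))^2\le C\sum_{y,y'}\nu_{n_0}\{y\}\,\nu_{n_0}\{y'\}\ \sigma_{n-n_0}\{g:\dist(gy,gy')<2r\}.
\]
The sum is finite. By \eqref{e:pair}, its upper limit as $n\to\infty$ is at most $\max_y\nu_{n_0}\{y\}+Cr^c$. Now let $n_0\to\infty$ and use Corollary~\ref{c:atoms}. We obtain $\limsup_n\sup_z\nu_n(B_r(z))\le Cr^{c/2}$. It remains to apply these bounds at the finitely many scales $r=e^{-j}$, $0\le j\le N$.
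\end{proof}

\subsection{An upper bound for nonnegative functions}

\begin{lemma}\label{l:upper}
Let $\nu$ be $(K,\kappa)$-regular at all scales $r\ge e^{-N}$, or let $\nu=\delta_x$ with $x\in\TT^d$ Diophantine. Then every Lipschitz function $\varphi\ge0$ satisfies
\[
\sigma_N*\nu(\varphi)\le CN\,\vol(\varphi)+Ce^{-cN}\|\varphi\|_{\Lip}.
\]
The constants depend on $\nu$ only through $(K,\kappa)$ or the Diophantine constant.
\end{lemma}

\begin{proof}
We may assume that $N$ is large. It suffices to find $c_0>0$ such that, for all small $\gamma$,
\begin{equation}\label{e:W}
W(\theta^{*k}*\delta_v*\nu,\vol)\le Ce^{-c_0N}\qquad(k\ge c_*N,\ |v|\le\gamma N).
\end{equation}
Indeed, if $|u|\le\gamma N$, then $\varphi\circ u$ has integral $\vol(\varphi)$ and norm at most $L^{\gamma N}\|\varphi\|_{\Lip}$. So the lemma follows from \eqref{e:dom} once $\gamma\log L<c_0/2$.

In case (i), take $\epsilon$ from (F3) for the exponent $\kappa/2$, and put $\delta=e^{-c_*N}$. Take $\gamma$ so small that $L^{\gamma N}\le\delta^{-\epsilon/4}$. For $r\in[\delta,\delta^\epsilon]$, the measure $\delta_v*\nu$ gives each $r$-ball mass at most $Kr^{3\kappa/4}\le r^{\kappa/2}$. It gives $\{\iota\le\delta^\epsilon\}$ mass at most $C\delta^{3\epsilon\kappa/4}$. Thus (F3) gives \eqref{e:W}.

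In case (ii), let $\beta>0$ be small and put $t=e^{-(d+1)\beta N}$. Apply (F4) to the frequencies $0<\|a\|\le e^{\beta N}$. The element $v$ preserves denominators. So, for small $\gamma$, all these Fourier coefficients of $\theta^{*k}*\delta_{vy}$ are smaller than $t$, unless $y$ is within $e^{-c'N}$ of a rational point with denominator at most $e^{C\beta N}$. Here $c'\in(0,1)$ and $C$ do not depend on $\beta$ or $\gamma$.

For regular $\nu$, the exceptional points $y$ have measure at most $Ke^{C(d+1)\beta N-\kappa c'N}$. This is at most $t$ if $\beta$ is small. A Diophantine point is not exceptional if $\beta$ is small. In either case, these Fourier coefficients of $\theta^{*k}*\delta_v*\nu$ are at most $2t$. Approximating a Lipschitz function by its Fej\'er mean, we bound the left side of \eqref{e:W} by $C(e^{-\beta N/2}+e^{d\beta N}t)\le Ce^{-\beta N/2}$.
\end{proof}

\subsection{A spectral estimate}
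The next lemma applies to arbitrary subsets of a sphere. The tensor power argument in its proof is Nevo's spectral transfer \cite{Nevo}.

\begin{lemma}\label{l:spec}
For $\mathcal P\subset S_j$, put $Pf(y)=e^{-hj}\sum_{g\in\mathcal P}f(gy)$. Then $\|Pf\|_2\le Ce^{-cj}\|f\|_2$ for all real $f\in L^2_0(X)$, with constants independent of $\mathcal P$ and $j$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the representation of $\Gamma$ on $L^2(G)$ by left translation in case (i). In case (ii), let it be the dual permutation representation on $\ell^2(\ZZ^d\setminus\{0\})$.

We claim that $\lambda(\theta)$ has spectral radius less than $1$. Otherwise it has approximate unit eigenvectors $f_n$ for an eigenvalue of modulus $1$. By uniform convexity, the probability densities $|f_n|^2$ are asymptotically invariant under each element of the support of $\theta$. Push them to projective space, by $g\mapsto[\Ad(g)w]$ for a fixed $w\ne0$, or by $a\mapsto[a]$. A limit measure is invariant under $H$. This contradicts Furstenberg's lemma, by which a strongly irreducible group with unbounded projective image preserves no probability measure on projective space.

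Since $\lambda$ preserves nonnegative functions, the claim and \eqref{e:dom} give $\|\lambda(\sigma_j)\|\le Ce^{-cj}$. In case (ii), taking Fourier coefficients gives $\|Pf\|_2\le Z_j\|\lambda(\sigma_j)\|\,\|f\|_2$, as required.

In case (i), let $\pi$ be the representation on $L^2_0(X)$, and let $\pi^{\otimes2k}$ embed in a multiple of $L^2(G)$. For real unit vectors $f,f'\in L^2_0(X)$, H\"older's inequality and the symmetry of $\sigma_j$ give
\[
|\langle Pf,f'\rangle|\le Z_j\Bigl(\sum_g\sigma_j(g)\langle\pi(g)f,f'\rangle^{2k}\Bigr)^{1/2k}\le Z_j\|\lambda(\sigma_j)\|^{1/2k}.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection{Reduction to nonnegative functions}

\begin{lemma}\label{l:split}
Let $f$ be a real function with $\vol(f)=0$ and $\|f\|_{\Lip}\le1$. For every $m\ge1$ there is a function $\varphi_m\ge0$ with
\[
\vol(\varphi_m)\le Ce^{-cm},\qquad\|\varphi_m\|_{\Lip}\le CL^{3m},
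\]
such that for all $n\ge4m$ and all probability measures $\nu$ on $X$,
\[
|\sigma_n*\nu(f)|\le Ce^{-cm}+C\sum_{j=m}^{2m}\sigma_{n-j}*\nu(\varphi_m).
\]
\end{lemma}

\begin{proof}
Write $g\in S_n\setminus E$ as $ua_1\cdots a_kv$. Let $g'$ be the shortest of the products $u,ua_1,\dots,ua_1\cdots a_k$ having length at least $m$.

If $g'$ does not exist, or if $|g'|>2m$, then a factor of length greater than $m$ starts at a position at most $m$. The factors belong to small sets. By \eqref{e:cut}, such elements, together with $E$, have $\sigma_n$-measure at most $Ce^{-cm}$.

By Proposition~\ref{p:renewal}(a), the remaining elements form a disjoint union of sets $\mathcal P_{ij}\mathcal Q_{i,n-j}$, with $1\le i\le q$ and $m\le j\le2m$. Here $\mathcal P_{ij}\subset S_j$ is the set of all products $ua_1\cdots a_l$ of type $i$ and length $j$ which first reach length $m$ at their last factor. The set $\mathcal Q_{i,n-j}\subset S_{n-j}$ consists of all products $a_1\cdots a_lv$ of type $i$ and length $n-j$. Multiplication is injective on $\mathcal P_{ij}\times\mathcal Q_{i,n-j}$.

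Let $P_{ij}$ be the operator attached to $\mathcal P_{ij}$ in Lemma~\ref{l:spec}. Since $\#S_n\ge e^{hn}$, the contribution of $\mathcal P_{ij}\mathcal Q_{i,n-j}$ to $\sigma_n*\nu(f)$ has absolute value at most
\[
e^{-h(n-j)}\sum_{g\in\mathcal Q_{i,n-j}}\int|P_{ij}f|(gy)\,d\nu(y)\le Z_{n-j}\;\sigma_{n-j}*\nu(|P_{ij}f|).
\]
Put $\varphi_m=\sum_{i,j}|P_{ij}f|$. Its integral is bounded by Lemma~\ref{l:spec}, and its Lipschitz norm is at most $CmL^{2m}$.
\end{proof}

\subsection{Conclusion of the proofs}
Let $f$ be as in Lemma~\ref{l:split}. All constants below are independent of $f$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Lemma~\ref{l:split}, and then Lemma~\ref{l:upper} with $N=n-j\ge n/2$. For $1\le m\le n/4$ we obtain
\[
|\sigma_n*\nu(f)|\le Cm\bigl(ne^{-cm}+e^{-cn}L^{3m}\bigr).
\]
Take $m=\lfloor\eta n\rfloor$, where $0<\eta<1/4$ and $3\eta\log L<c/2$. The right side is then exponentially small.
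\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Write $\nu_n=\sigma_n*\delta_x$, and fix $m$ and $N$. For large $n$ and $m\le j\le2m$, the measures $\nu_{n-j-N}$ are $(K,\kappa)$-regular at all scales $r\ge e^{-N}$, by Proposition~\ref{p:regular}. The constants $K,\kappa$ do not depend on $N$. By \eqref{e:cut}, we have $\nu_{n-j}\le C\sigma_N*\nu_{n-j-N}$. Lemmas~\ref{l:split} and~\ref{l:upper} now give
\[
\limsup_{n\to\infty}|\nu_n(f)|\le Cm\bigl(Ne^{-cm}+e^{-cN}L^{3m}\bigr),
\]
with $C,c$ independent of $m$ and $N$. Put $N=m^2$ and let $m\to\infty$. It follows that $\nu_n(f)\to\vol(f)$ for every bounded Lipschitz function $f$. As these are probability measures, the same holds for every bounded continuous function.
\end{proof}

\end{document}
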